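\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\KSp}{\mathrm{KSp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ch}{\mathrm{ch}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
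\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Irregular primes and Nielsen realization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed smooth manifold of dimension $2n\geq 6$ with at least $24$ connected summands $S^n\times S^n$. We prove that no finite-index subgroup of its mapping class group is realized by diffeomorphisms, or even by a smooth bundle over its classifying space. The obstruction is a congruence, valid in every dimension, for the representations of arithmetic groups on the homology of compact manifolds. We determine exactly the odd primes for which this congruence holds: they are the ones dividing numerators of zeta values.

The proof tests the index theorem for flat bundles against Galois conjugates of families of supersingular abelian varieties.
\end{abstract}

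\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and results}
Let $M$ be a closed smooth manifold and $\Mod(M)=\pi_0\Diff(M)$ its mapping class group. A subgroup $\pi\leq\Mod(M)$ is \emph{realized} if it lifts to $\Diff(M)$. It is \emph{coherently realized} if $B\pi\to B\Mod(M)$ lifts up to homotopy to $B\Diff(M)$, that is, if some smooth $M$-bundle over $B\pi$ has the given monodromy. A realized subgroup is coherently realized, by the Borel construction. The Nielsen realization problem asks which subgroups have these properties. Mann and Tshishiku \cite[\S1]{MT} pose it for manifolds of dimension at least $3$; for the coherent version see for instance \cite{LS}.

We are concerned with subgroups of finite index, for which arguments with torsion elements are not available. For a surface of large genus, Morita \cite{Mo} showed that no such subgroup is realized by $C^2$ diffeomorphisms, although every subgroup is coherently realized \cite{EE}. Giansiracusa, Kupers and Tshishiku \cite{GKT} proved the analogue of Morita's theorem for the K3 manifold. In higher dimensions the basic examples are
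\[
W_g^{2n}=\#^g\,(S^n\times S^n).
\]
Their mapping class groups contain finite-index subgroups of $\SL_g(\Z)$, so the solution of Zimmer's conjecture \cite{BFH} rules out realization by $C^2$ diffeomorphisms when $g>2n+1$. All these arguments need a group that is large relative to the dimension of the manifold, and none of them applies to bundles that are not flat. Our first result has neither limitation.

\begin{theorem}\label{nielsen}
Let $n\geq3$, and let $M$ be a closed connected smooth $2n$-manifold having $W_{24}^{2n}$ as a connected summand. Then no finite-index subgroup of $\Mod(M)$ is coherently realized. In particular, none is realized by $C^1$ diffeomorphisms.
\end{theorem}

The number $24$ appears because $691$ divides the numerator of $\zeta(-11)$.

\subsubsection{Statement of the main theorem}
Let $g\geq 2$, let $\Gamma\leq\Sp_{2g}(\Z)$ have finite index, and let $E\to B\Gamma$ be a smooth bundle with compact fibre $M$. For example, $E$ may come from a smooth action of $\Gamma$ on $M$. On a subgroup of finite index, each representation $H_i(M;\Q)$ of $\Gamma$ agrees with a unique representation of the algebraic group $\Sp_{2g}$ \cite[\S16]{BMS}. We therefore have a virtual character
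\[
\chi_E=\sum_i(-1)^i[H_i(M;\Q)]\in\Rep(\Sp_{2g}).
\]
Which characters occur?

We measure a character by its \emph{higher Dynkin indices} $D_2,D_4,\dots$, recalled in \S\ref{dynkin}. These are additive integer-valued functions on $\Rep(\Sp_{2g})$. They vanish on the trivial representation, and on the standard representation $V$ and its symmetric square they are
\[
D_t(V)=1,\qquad D_t(\mathrm{Sym}^2V)=2g+2^{t-1}.
\]

\medskip
\begin{quote}
\textbf{Main theorem.} Let $p$ be an odd prime and $t$ an even integer with $2\leq t\leq g$. Let $\Gamma$ and $E$ be as above.
\begin{itemize}
\item[(i)] If $p$ divides the numerator of $\zeta(1-t)$, then $p$ divides $D_t(\chi_E)$.
\item[(ii)] If $t\leq p-3$, then $D_t(\chi_E)$ annihilates $K_{2t-2}(\Z)\otimes\Z_p$.
\item[(iii)] There is a real-analytic action of $\Sp_{2g}(\Z)$ on a closed manifold for which $D_t(\chi_E)$ has the same $p$-adic valuation as the numerator of $\zeta(1-t)$.
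\end{itemize}
\end{quote}
\medskip

Thus an odd prime divides $D_t(\chi_E)$ for all $E$ if and only if it divides the numerator of $\zeta(1-t)$. For $t\leq p-3$, the order of the group in (ii) is the $p$-part of that numerator. So (ii) and (iii) give the exact power of $p$ whenever this group is cyclic. Cyclicity follows from Vandiver's conjecture, which is known for $p<2^{31}$ \cite{We,HHO}.

\subsubsection{Consequences}
Suppose that $\chi_E=aV+b$ with $a,b\in\Z$. Then $a$ is divisible by $691$ if $g\geq12$, by $691\cdot3617$ if $g\geq16$, and so on. Theorem \ref{nielsen} comes from the case $a=\pm2$. The same observation shows that, for a highly connected manifold with a large indefinite or skew-symmetric intersection form, no finite-index subgroup of the automorphism group of the form is realized by a bundle (Corollary \ref{highly}). This includes simply connected $4$-manifolds.

\begin{remark}
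We do not claim that the bound $24$ is optimal. Our argument says nothing about the prime $2$, or about actions by homeomorphisms.
\end{remark}

\subsection{Relation to earlier work}
Bismut and Lott \cite{BL} showed that the real Borel classes of the alternating sum of the homology representations of a smooth bundle vanish. Real classes stay nonzero on finite covers, so this already constrains actions of lattices. However, Borel classes vanish on self-dual representations, and all representations of $\Sp_{2g}$ are self-dual. We use the integral refinement of the Bismut--Lott theorem due to Dwyer, Weiss and Williams \cite{DWW}, and our obstruction is a torsion class.

Torsion classes of flat bundles often die on a finite cover. For instance, flat complex vector bundles over finite complexes become trivial on one \cite{DS}. The work is to show that our class does not die. The closest earlier result is Calegari's description of the stable homology of congruence subgroups of $\SL_N(\Z)$ \cite{Ca}, which points to the same phenomenon for large $N$. We do not use it. We use instead the theorem of Feng, Galatius and Venkatesh \cite{FGV} on symplectic $K$-theory, which gives an explicit range of $g$.

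For certain odd $n$, Krannich and Randal-Williams \cite{KRW} showed that $\Mod(W_g^{2n})$ is not residually finite, which prevents finite-index subgroups of $\Sp_{2g}(\Z)$ from lifting even to mapping classes. The groups used in Theorem \ref{nielsen} do lift to mapping classes.

\subsection{Method of proof and outline of paper}
A representation of $\Gamma$ pairs with $H_{2t-2}(\Gamma;\Z_p)$ to give elements of $K_{2t-2}(\Z)\otimes\Z_p$. The index theorem says that the pairing with $\chi_E$ is zero. We need enough homology classes, on an arbitrarily deep congruence subgroup, whose pairing with $V$ is not zero.

We compute this pairing on no individual class. In characteristic $\ell$, the moduli space of abelian varieties contains simply connected complete families. They lift to every level prime to $\ell$, and suitable ones have Chern number prime to $p$. By \cite{FGV}, the Galois conjugates of any class with such a Chern number generate all of symplectic $K$-theory in that degree. Galois conjugation preserves the level, so this gives what we need.

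\begin{itemize}
\item \S\ref{recollections}, \emph{Recollections:} we review Dynkin indices, \'etale Chern characters, the index theorem and the results of \cite{FGV}.
\item \S\ref{cycles}, \emph{Supersingular cycles at every level:} we construct the homology classes. The output is Proposition \ref{enough}.
\item \S\ref{mainproof}, \emph{Proof of the main theorem:} we show that on these classes the pairing with $\chi$ is $D_t(\chi)$ times the pairing with $V$. We then build the examples for (iii).
\item \S\ref{consequences}, \emph{Nielsen realization:} we deduce Theorem \ref{nielsen}.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item $\Gamma(N)\leq\Sp_{2g}(\Z)$ is the principal congruence subgroup of level $N$. For $g\geq2$, every finite-index subgroup contains some $\Gamma(N)$ \cite{BMS}.
\item $\mathcal A_g$ is the moduli stack of principally polarized abelian varieties, and $\omega$ is its Hodge bundle.
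\item $B_t$ is the Bernoulli number, so that $\zeta(1-t)=-B_t/t$ for even $t\geq 2$.
\item From \S\ref{chern} through \S\ref{proofii}, $p$ is a prime and $t$ is even, with
\[
2\leq t\leq p-3,\qquad t\leq g,\qquad \nu:=2t-2.
\]
\end{itemize}

\section{Recollections}\label{recollections}

This section collects the known results that we use and puts them in the form we need. Its outputs are Proposition \ref{index}, which says that a certain pairing vanishes, and Corollary \ref{galois}, which gives a criterion for it not to vanish.

\subsection{Dynkin indices}\label{dynkin}
The ring $\Rep(\Sp_{2g})$ is the polynomial ring $\Z[\Lambda^1V,\dots,\Lambda^gV]$. Let $\pm x_1,\dots,\pm x_g$ be the weights of $V$. For a virtual character $\chi=\sum m_\mu e^\mu$ put
\[
\ch_j(\chi)=\frac1{j!}\sum_\mu m_\mu\,\mu^j\in\Q[x_1,\dots,x_g].
\]
The Weyl-invariant polynomials are freely generated by $\ch_2(V),\ch_4(V),\dots,\ch_{2g}(V)$.

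\begin{definition}[cf.\ \cite{OP}]
For even $t$ with $2\leq t\leq 2g$, let $D_t(\chi)$ be the coefficient of $\ch_t(V)$ when $\ch_t(\chi)$ is written as a polynomial in these generators.
\end{definition}

Call an additive map $\delta$ on $\Rep(\Sp_{2g})$ a \emph{derivation} if
\[
\delta(\chi\chi')=\dim\chi\cdot\delta(\chi')+\dim\chi'\cdot\delta(\chi).
\]
A derivation is determined by its values on the $\Lambda^kV$. Since $\ch$ is multiplicative, $D_t$ is a derivation.

For formal Chern roots $y_1,\dots,y_{2g}$ of $V$ we have
\[
\log\prod_{a}(1+ue^{y_a})=2g\log(1+u)+\sum_{j\geq1}\ch_j(V)\sum_{i\geq1}(-1)^{i-1}i^{j-1}u^i .
\]
Exponentiating gives the universal identity
\begin{equation}\label{lambda}
\ch_t(\Lambda^kV)=d_{t,k}\,\ch_t(V)+(\text{decomposable terms}),
\end{equation}
where
\[
d_{t,k}=\sum_{i=1}^k(-1)^{i-1}i^{t-1}\binom{2g}{k-i}.
\]
The decomposable terms are products of at least two of $\ch_1(V),\dots,\ch_{t-1}(V)$. By Newton's identities their coefficients lie in $\Z[1/t!]$. Thus $D_t(\Lambda^kV)=d_{t,k}$, and Fermat's little theorem gives the following.

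\begin{lemma}\label{congruence}
The function $D_t$ takes integer values. If $t\equiv t'\pmod{p-1}$, then $D_t\equiv D_{t'}\pmod p$. \qed
\end{lemma}

\subsection{\'Etale Chern characters}\label{chern}
Let $\OO=\Z[1/pd]$ for some $d\geq1$, and let $q$ be a power of $p$. For a space $X$ put
\[
\HH^i(X,j)=H^i\bigl(X;\,R\Gamma_{\text{\'et}}(\OO,\mu_q^{\otimes j})\bigr).
\]
This is cohomology with constant coefficients in a complex. These groups have cup products. A class $z\in H_r(X;\Z_p)$ defines a slant product
\[
-/z\colon \HH^i(X,j)\to H^{i-r}(\OO,\mu_q^{\otimes j}).
\]

A representation $\rho$ of a group $G$ on a finite free $\OO$-module has Chern classes $c_j(\rho)\in\HH^{2j}(BG,j)$ \cite{Gr,So}. They obey the usual formulas for sums, tensor products and exterior powers. As $t<p$, the classes $\ch_1(\rho),\dots,\ch_t(\rho)$ are defined. For $z\in H_\nu(G;\Z_p)$ set
\[
\langle\rho,z\rangle=\varprojlim_q\ \ch_t(\rho)/z\ \in\ \mathcal H(\OO):=H^2(\OO,\Z_p(t)).
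\]

The universal case is a homomorphism $\kappa\colon H_\nu(\GL(\OO);\Z_p)\to\mathcal H(\OO)$, with $\langle\rho,z\rangle=\kappa(\rho_*z)$. Additivity of $\ch_t$ gives
\begin{equation}\label{additive}
\kappa(\oplus_*u)=\kappa(\mathrm{pr}_{1*}u)+\kappa(\mathrm{pr}_{2*}u)\qquad\text{for }u\in H_\nu(\GL(\OO)\times\GL(\OO);\Z_p).
\end{equation}
Each component of $\Omega^\infty K(\OO)$ has the homology of $\GL(\OO)$. So for connected $X$, the formula $\langle\xi,z\rangle=\kappa(\xi_*z)$ makes sense for every $\xi\colon X\to\Omega^\infty K(\OO)$. It is additive in $\xi$ by \eqref{additive}. We also write $\kappa$ for its composite with the Hurewicz map.

We need three facts.
\begin{itemize}
\item[(K1)] The map $\kappa\colon K_\nu(\Z)\otimes\Z_p\to\mathcal H(\Z[1/p])$ is an isomorphism. Up to the unit $\pm(t-1)!$ it is Soul\'e's Chern class. This is surjective by \cite[Theorem 6]{So}, and the two finite groups have the same order by the theorem of Voevodsky and Rost; see \cite{We}.
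\item[(K2)] The order of this group is the $p$-part of the numerator of $B_t/t$. This is a consequence of the theorem of Mazur and Wiles; see \cite{We}.
\item[(K3)] The map $\mathcal H(\Z[1/p])\to\mathcal H(\OO)$ is injective. In the localization sequence, its kernel is a quotient of a sum of groups $H^0(\F_\ell,\Z_p(t-1))$ with $\ell\neq p$, and these vanish.
\end{itemize}

\subsection{The index theorem}
Let $E\to B$ be a smooth bundle with compact fibre $M$, over a connected finite complex. Assume that each $H_i(M;\OO)$ is free. The theorem of Dwyer, Weiss and Williams \cite[Introduction and \S8]{DWW}, applied to the trivial local system on $E$, says that the map
\[
\xi=\sum_i(-1)^i[H_i(M;\OO)]\colon B\to\Omega^\infty K(\OO)
\]
is homotopic to the composite
\[
B\longrightarrow Q(E_+)\longrightarrow Q(S^0)\longrightarrow\Omega^\infty K(\OO).
\]
Here $Q=\Omega^\infty\Sigma^\infty$, the first map is the Becker--Gottlieb transfer, and the last is the unit.

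\begin{proposition}\label{index}
For every $z\in H_\nu(B;\Z_p)$ we have $\sum_i(-1)^i\langle H_i(M;\OO),z\rangle=0$.
\end{proposition}

\begin{proof}
By Serre, the stable homotopy groups of spheres in degrees $0<i<2p-3$ are finite of order prime to $p$. So $H_i(Q(S^0);\Z_p)=0$ in these degrees. Since $0<\nu<2p-3$, we get $\xi_*z=0$.
\end{proof}

\subsection{The Galois action on symplectic $K$-theory}
The group $H_*(\Sp_{2g}(\Z);\Z_p)$ is the \'etale homology of $\mathcal A_{g,\C}$. Since $\mathcal A_g$ is defined over $\Q$, the group $\Aut(\C)$ acts on it.

Following \cite{FGV}, call a class in $H_\nu(\Sp_\infty(\Z);\Z_p)$ \emph{integrally decomposable} if it lies in the span of the following classes:
\begin{itemize}
\item Pontryagin products of two classes of positive degree;
\item Bocksteins of such products formed with $\Z/p^a$ coefficients.
\end{itemize}
Write $\KSp_\nu$ for the $p$-adic symplectic $K$-group $\KSp_\nu(\Z;\Z_p)$. It also carries an action of $\Aut(\C)$, and the Hurewicz map is equivariant.

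\begin{theorem}[{\cite[Theorems 3.5, 7.8 and \S8]{FGV}}]\label{fgv}
\leavevmode
\begin{itemize}
\item[(a)] The map $c_B\colon\KSp_\nu\to K_\nu(\Z)\otimes\Z_p$ induced by $\Sp\subset\GL$ is surjective.
\item[(b)] Pairing with $\ch_{t-1}(\omega)$ defines an equivariant surjection $c_H\colon\KSp_\nu\to\Z_p(t-1)$, and the action on its kernel is trivial. This extension is initial among the extensions of $\Z_p(t-1)$ by a finitely generated $\Z_p$-module with trivial action, as continuous modules for the Galois group through which the action factors.
\item[(c)] Since $\nu\leq2p-2$, the Hurewicz map identifies $\KSp_\nu$ with the quotient of $H_\nu(\Sp_\infty(\Z);\Z_p)$ by the integrally decomposable classes.
\end{itemize}
\end{theorem}

By (c) there is a map
\[
h\colon H_\nu(\Sp_{2g}(\Z);\Z_p)\to\KSp_\nu .
\]
It is equivariant, because the maps $\mathcal A_a\times\mathcal A_b\to\mathcal A_{a+b}$ are defined over $\Q$.

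An integrally decomposable class is a sum of classes $\oplus_*u$ in which $u$ has zero image under both projections. By \eqref{additive}, such classes pair trivially with $V$. For the same reason they pair trivially with $\ch_{t-1}(\omega)$. Hence, taking $\OO=\Z[1/p]$,
\begin{equation}\label{hformulas}
\langle V,z\rangle=\kappa\bigl(c_B(h(z))\bigr),\qquad \ch_{t-1}(\omega)(z)=c_H(h(z)).
\end{equation}

\begin{corollary}\label{galois}
Let $Z\subset H_\nu(\Sp_{2g}(\Z);\Z_p)$ be a $\Z_p$-submodule stable under $\Aut(\C)$. Suppose that $\ch_{t-1}(\omega)$ takes a unit value on some element of $Z$. Then $\langle V,-\rangle$ maps $Z$ onto $\mathcal H(\Z[1/p])$.
\end{corollary}

\begin{proof}
The submodule $h(Z)$ surjects onto $\Z_p(t-1)$, so it is an extension of the kind considered in (b). There is therefore a morphism of extensions $\KSp_\nu\to h(Z)$. Its composite with the inclusion is an endomorphism of an initial object, and so is the identity. Hence $h(Z)=\KSp_\nu$. Now apply (a), (K1) and \eqref{hformulas}.
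\end{proof}

\section{Supersingular cycles at every level}\label{cycles}

In this section we construct the homology classes on which the index theorem will be tested. Besides coming from a deep congruence subgroup, they must have the following property, which will let us discard cup products.

\begin{definition}
A class $z\in H_\nu(X;\Z_p)$ is \emph{even} if its image under the diagonal is a sum of cross products $u\times v$ of classes $u,v\in H_*(X;\Z_p)$ of even degree.
\end{definition}

The even classes form a submodule, and maps of spaces preserve them.

\begin{proposition}\label{enough}
For every $N\geq3$ there is a submodule $Z\subset H_\nu(\Sp_{2g}(\Z);\Z_p)$ such that:
\begin{itemize}
\item[(a)] $Z$ lies in the image of $H_\nu(\Gamma(N);\Z_p)$;
\item[(b)] every element of $Z$ is even;
\item[(c)] $\langle V,-\rangle$ maps $Z$ onto $\mathcal H(\Z[1/p])$.
\end{itemize}
\end{proposition}

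We construct a family in characteristic $\ell$ in \S\ref{family}, compute its Chern number in \S\ref{number}, and pass to characteristic zero in \S\ref{conjugates}.

\subsection{A family over a flag variety}\label{family}
The construction is that of Moret-Bailly \cite{MB}, in the higher-dimensional form studied by Hoeve \cite{Ho}.

Choose a prime $\ell\nmid2N$ with $\ell\equiv-1\pmod p$. Put $k=\overline{\F}_\ell$ and $m=t/2$. The square of a supersingular elliptic curve over $k$ has a polarization whose kernel is the Frobenius kernel $\alpha_\ell^2$ \cite{MB}. Let $(A_0,\lambda)$ be the product of $m$ copies of this polarized surface, and let $U=\Lie(A_0)$, a vector space of dimension $t$.

For a vector bundle $L$ on a $k$-scheme, let $L[F]$ be the Frobenius kernel of the corresponding vector group. Its Cartier dual is $L^\vee[F]$, and homomorphisms $L[F]\to L'[F]$ correspond to linear maps $L\to L'$. We have $\ker\lambda=U[F]$. So the commutator pairing on $\ker\lambda$ corresponds to a symplectic form on $U$. A subbundle $L$ is isotropic for this form exactly when $L[F]$ is isotropic for the pairing.

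Let $Y$ be the variety of complete isotropic flags $L_1\subset\dots\subset L_m=L$ in $U$, and put
\[
A=(A_0\times Y)/L[F].
\]
The subgroup $L[F]$ is isotropic of order $\ell^m$, and $\ker\lambda$ has order $\ell^{2m}$. So $\lambda$ descends to a principal polarization on the abelian scheme $A\to Y$; see \cite[\S23]{Mu} and \cite{Ho}.

The quotient map has degree prime to $N$, so $A[N]$ is constant. Multiply $A$ by a constant principally polarized abelian variety of dimension $g-t$, and choose a level structure. This gives a morphism
\[
f\colon Y\to\mathcal A_g(N)_k
\]
to the moduli scheme with full symplectic level $N$ structure.

\subsection{Its Chern number}\label{number}
For a variety $X$ over an algebraically closed field of characteristic different from $p$, we write $H_*(X;\Z_p)$ for the homology of the dual of the complex $R\Gamma_{\text{\'et}}(X,\Z_p)$. We fix a trivialization of $\Z_p(1)$.

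\begin{lemma}\label{unit}
There is a class $w\in H_\nu(Y;\Z_p)$ on which $\ch_{t-1}(f^*\omega)$ takes a unit value.
\end{lemma}

\begin{proof}
Let $F$ be the absolute Frobenius of $Y$. The group $L[F]$ is the kernel of two isogenies of smooth commutative groups, namely $A_0\times Y\to A$ and the relative Frobenius $L\to F^*L$. The kernel and cokernel of the differential of such an isogeny depend only on the kernel of the isogeny. The differential of Frobenius is zero, so there is an exact sequence
\[
0\to L\to U\otimes\OO_Y\to\Lie(A)\to F^*L\to0 .
\]
Put $y_i=c_1(L_i/L_{i-1})$. The Chern roots of $F^*L$ are $\ell y_1,\dots,\ell y_m$. Since $t-1=2m-1$ is odd,
\[
\ch_{t-1}(f^*\omega)=-\frac{\ell^{t-1}-1}{(t-1)!}\sum_{i=1}^m y_i^{2m-1}.
\]
The scalar is a $p$-adic unit, because $\ell^{t-1}-1\equiv-2\pmod p$ and $t<p$.

The variety $Y$ is an iterated projective bundle with fibres of dimensions $2m-1,2m-3,\dots,1$. Therefore
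\[
\int_Y y_1^{2m-1}y_2^{2m-3}\cdots y_m=\pm1 .
\]
Triviality of $U$ gives $\prod_i(T-y_i^2)=T^m$, and hence $y_i^{2m}=0$ for each $i$. Let
\[
w=(y_2^{2m-3}\cdots y_m)\cap[Y],
\]
a class of degree $2(2m-1)=\nu$. Then $y_1^{2m-1}$ takes the value $\pm1$ on $w$. For $i\geq2$, the class $y_i^{2m-1}$ takes the value $0$, because $y_i$ divides the monomial defining $w$.
\end{proof}

\subsection{Specialization and conjugation}\label{conjugates}

\begin{proof}[Proof of Proposition \ref{enough}]
Over the Witt vectors of $k$, the scheme $\mathcal A_g(N)$ is smooth. It has a smooth proper compactification whose boundary is a relative normal crossings divisor \cite[IV.6.7]{FC}. The same is then true of its square. Since $\ell\neq p$, specialization gives an isomorphism
\[
H_*(\mathcal A_g(N)_k;\Z_p)\cong H_*(\mathcal A_g(N)_\C;\Z_p)=H_*(\Gamma(N);\Z_p).
\]
It respects diagonals, cross products and the Chern classes of $\omega$.

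Let $z\in H_\nu(\Sp_{2g}(\Z);\Z_p)$ be the image of $f_*w$. The homology of $Y$ is free and concentrated in even degrees. So $w$ is even by the K\"unneth formula, and therefore $z$ is even. By Lemma \ref{unit}, $\ch_{t-1}(\omega)$ takes a unit value on $z$.

Let $Z$ be the $\Z_p$-span of the conjugates of $z$ under $\Aut(\C)$. Part (c) is Corollary \ref{galois}. The action of $\Aut(\C)$ commutes with the diagonal and with cross products, which gives (b).

For (a), consider the scheme over $\Q$ that classifies level $N$ structures which are symplectic up to a scalar. It maps to $\mathcal A_g$ over $\Q$, so the image of its homology is stable under $\Aut(\C)$. Over $\C$ it is a disjoint union of copies of the covering of $\mathcal A_g$ defined by $\Gamma(N)$. So this image is the image of $H_\nu(\Gamma(N);\Z_p)$. It contains $z$, and hence $Z$.
\end{proof}

\section{The main theorem and its proof}\label{mainproof}

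We first evaluate an arbitrary character on an even class. Parts (ii) and (i) of the main theorem follow in \S\ref{proofii} and \S\ref{proofi}. The examples for (iii) are constructed in \S\ref{kummer}.

\subsection{Pairing a character with an even class}
Write $\chi\in\Rep(\Sp_{2g})$ as a polynomial in the $\Lambda^kV$, and use the lattices $\Lambda^k\Z^{2g}$. This makes $\chi$ a virtual representation of $\Sp_{2g}(\Z)$ over $\Z$, so $\langle\chi,z\rangle\in\mathcal H(\OO)$ is defined.

\begin{lemma}\label{linear}
If $z\in H_\nu(\Sp_{2g}(\Z);\Z_p)$ is even, then $\langle\chi,z\rangle=D_t(\chi)\,\langle V,z\rangle$.
\end{lemma}

\begin{proof}
Put $X=B\Sp_{2g}(\Z)$. Let $\alpha\in\HH^{2a}(X,a)$ and $\beta\in\HH^{2b}(X,b)$, where $a,b>0$ and $a+b=t$. We claim that $(\alpha\smile\beta)/z=0$.

Write the image of $z$ under the diagonal as $\sum u_i\times v_i$, with $u_i$ and $v_i$ of even degree. Then
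\[
(\alpha\smile\beta)/z=\sum_i(\alpha/u_i)\smile(\beta/v_i).
\]
In each term the two factors have even degrees adding up to $2$. So one of them has degree at most $0$. Cohomology in negative degrees vanishes, and $H^0(\OO,\mu_q^{\otimes j})=0$ for $0<j<p-1$. This proves the claim.

By the claim and the multiplicativity of $\ch$, the map $\chi\mapsto\langle\chi,z\rangle$ is a derivation. By the claim and \eqref{lambda}, its value on $\Lambda^kV$ is $d_{t,k}\langle V,z\rangle$. The derivation $\chi\mapsto D_t(\chi)\langle V,z\rangle$ has the same values, so the two agree.
\end{proof}

\subsection{Proof of (ii)}\label{proofii}
Choose $N\geq3$ so that $\Gamma(N)\leq\Gamma$ and each $H_i(M;\Q)$ is algebraic on $\Gamma(N)$. Restrict $E$ to $B\Gamma(N)$, which has the homotopy type of a finite complex.

Write $\chi_E=P^+-P^-$, where $P^\pm$ are direct sums of tensor products of exterior powers of $V$. By complete reducibility there is an isomorphism of representations of $\Gamma(N)$,
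\[
H_{\mathrm{even}}(M;\Q)\oplus P^-\cong H_{\mathrm{odd}}(M;\Q)\oplus P^+ .
\]
Choose $d$ so that each $H_i(M;\OO)$ is free over $\OO=\Z[1/pd]$, and so that this isomorphism and its inverse are defined over $\OO$. Proposition \ref{index} now shows that $\langle\chi_E,z\rangle=0$ in $\mathcal H(\OO)$ for every $z$ in the image of $H_\nu(\Gamma(N);\Z_p)$.

Take $Z$ as in Proposition \ref{enough}. For $z\in Z$, parts (a) and (b) of that proposition and Lemma \ref{linear} give
\[
D_t(\chi_E)\,\langle V,z\rangle=0\quad\text{in }\mathcal H(\OO).
\]
By (K3), the same holds in $\mathcal H(\Z[1/p])$. By part (c), every element of that group has the form $\langle V,z\rangle$ with $z\in Z$. So $D_t(\chi_E)$ annihilates it, and (K1) finishes the proof. \qed

\subsection{Proof of (i)}\label{proofi}
We now drop the assumption $t\leq p-3$. Suppose that the odd prime $p$ divides the numerator of $B_t/t$. By the von Staudt--Clausen theorem, $p-1$ does not divide $t$. Let $t_0$ be the residue of $t$ modulo $p-1$. It is even, with $2\leq t_0\leq p-3$ and $t_0\leq t\leq g$.

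By Kummer's congruence, $p$ divides the numerator of $B_{t_0}/t_0$. So $K_{2t_0-2}(\Z)\otimes\Z_p\neq0$ by (K2), and (ii) shows that $p$ divides $D_{t_0}(\chi_E)$. By Lemma \ref{congruence}, $p$ divides $D_t(\chi_E)$. \qed

\subsection{Proof of (iii)}\label{kummer}
We use a Kummer construction, together with the blow-up of fixed points introduced for lattice actions by Katok and Lewis \cite{KL}.

Let $\ell$ be an odd prime that is a primitive root modulo $p^2$. Consider the torus
\[
T=\Z^{2g}\otimes\Z[\zeta_\ell]\otimes\R/\Z .
\]
It has commuting actions of $\Sp_{2g}(\Z)$ and of the cyclic group $C=\langle\zeta_\ell\rangle$. The group $C$ has $\ell^{2g}$ fixed points and acts freely elsewhere. Replace each fixed point by its sphere of tangent directions, and divide by $C$. The result is a compact manifold $M_0$ whose boundary is a union of lens spaces. Let $M$ be the double of $M_0$.

In polar coordinates at the fixed points, $\gamma\in\Sp_{2g}(\Z)$ acts by
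\[
(u,r)\mapsto\bigl(\gamma u/|\gamma u|,\ |\gamma u|\,r\bigr).
\]
This formula extends to $r<0$, so the action on $M$ is real-analytic.

The subgroup $\Gamma(\ell)$ fixes every fixed point of $C$, and it acts trivially on the rational homology of the boundary. Modulo trivial characters, the character of $M$ is therefore twice that of the $C$-invariants of
\[
\sum_i(-1)^iH_i(T;\Q)=\sum_i(-1)^i\Lambda^i\bigl(V\otimes\Q(\zeta_\ell)\bigr).
\]
Averaging over $C$, the character of these invariants is
\begin{equation}\label{average}
\frac1\ell\prod_\mu(1-e^\mu)^{\ell-1}+\frac{\ell-1}{\ell}\prod_\mu\frac{1-e^{\ell\mu}}{1-e^\mu},
\end{equation}
where $\mu$ runs over the $2g$ weights of $V$.

The first product vanishes to order $2g(\ell-1)>t$, so it does not contribute to $D_t$. For the second we use
\[
\log\frac{e^x-1}{x}=\frac x2+\sum_{j\geq2}\frac{B_j}{j}\frac{x^j}{j!}.
\]
This shows that the second product in \eqref{average} equals
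\[
\ell^{2g}\exp\Bigl(\sum_{j\geq2}(\ell^j-1)\frac{B_j}{j}\,\ch_j(V)\Bigr).
\]
Hence the bundle $E$ associated with this action has
\[
D_t(\chi_E)=2(\ell-1)\,\ell^{2g-1}\,(\ell^t-1)\,\frac{B_t}{t}.
\]

The factor $2(\ell-1)\ell^{2g-1}$ is prime to $p$. If $p-1$ does not divide $t$, then $\ell^t-1$ is prime to $p$ and $B_t/t$ is $p$-integral. If $p-1$ divides $t$, then $v_p(\ell^t-1)=1+v_p(t)=-v_p(B_t/t)$. In both cases $D_t(\chi_E)$ has the same valuation as the numerator of $B_t/t$. \qed

\section{Nielsen realization}\label{consequences}

We apply the main theorem with $g=t=12$. Since $\zeta(-11)=691/32760$, it gives the following statement.
\begin{equation}\label{691}
\begin{minipage}{0.85\linewidth}
If $\Gamma\leq\Sp_{24}(\Z)$ has finite index, and $E\to B\Gamma$ is a smooth bundle with compact fibre and $\chi_E=aV+b$, then $691$ divides $a$.
\end{minipage}
\end{equation}
To deduce Theorem \ref{nielsen}, it remains to map such a group to $\Mod(M)$.

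\subsection{Lifting to mapping classes}
Let $n\geq3$. Let $W$ be $W_{24}^{2n}$ with an open disc removed, and put $\Pi=\pi_0\Diff_\partial(W)$. Write
\[
H=H_n(W;\Z)=P\oplus P^\vee,
\]
where $P\cong\Z^{24}$ is spanned by the spheres $S^n\times\mathrm{pt}$.

By Kreck \cite{Kre} (see also \cite{Kra}), $\Pi$ has a finite central subgroup $\Theta$ and there is an exact sequence
\begin{equation}\label{kreck}
1\to\Hom(H,S)\to\Pi/\Theta\to G\to1 .
\end{equation}
Here $S$ is the image of $\pi_n\mathrm{SO}(n)$ in $\pi_n\mathrm{SO}(n+1)$, and $G$ is the group of automorphisms of $H$ preserving the intersection form and Wall's quadratic refinement. The action of $G$ on $\Hom(H,S)$ is the natural one. The group $G$ contains $\GL(P)=\GL_{24}(\Z)$, acting on $P\oplus P^\vee$.

\begin{lemma}\label{lift}
Some finite-index subgroup of $\SL_{24}(\Z)\leq G$ lifts to $\Pi$.
\end{lemma}

\begin{proof}
For $i\leq2$ we have $H_i(\GL(P);P)=0$. Indeed, these groups lie in the stable range \cite{vdK}, and the stable groups vanish \cite{Be}. Applying the inverse transpose gives the same for $P^\vee$. By universal coefficients, $H^2(\GL(P);\Hom(H,S))=0$. So \eqref{kreck} splits over $\GL(P)$.

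Pulling back $\Pi$ along a splitting gives a central extension of $\SL_{24}(\Z)$ by $\Theta$. The universal central extension of $\SL_{24}(\Z)$ is the Steinberg group $\St_{24}(\Z)$, with kernel $K_2(\Z)=\Z/2$ \cite{Mi}. We obtain a homomorphism $\St_{24}(\Z)\to\Pi$ over $G$.

The map $K_2(\Z)\to K_2(\Z/4)$ is an isomorphism \cite{DeSt}. So the kernel of $\St_{24}(\Z)\to\St(\Z/4)$ has finite index, and it injects into $\SL_{24}(\Z)$. Its image is the required subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nielsen}]
Extending diffeomorphisms by the identity gives a homomorphism $\Pi\to\Mod(M)$. Restrict the lift of Lemma \ref{lift} along $\Sp_{24}(\Z)\leq\SL_{24}(\Z)$. This gives a finite-index subgroup $\Gamma_0\leq\Sp_{24}(\Z)$ and a homomorphism $\phi\colon\Gamma_0\to\Mod(M)$. By Mayer--Vietoris, $\Gamma_0$ acts on $H_n(M;\Q)$ as the sum of $V\oplus V^\vee\cong V^{\oplus2}$ and a trivial representation. It acts trivially in all other degrees.

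Suppose that a finite-index subgroup $\pi\leq\Mod(M)$ is coherently realized, and put $\Gamma=\phi^{-1}(\pi)$. Pulling back the bundle over $B\pi$ gives a smooth bundle $E\to B\Gamma$ with
\[
\chi_E=(-1)^n\,2V+b\qquad\text{for some }b\in\Z .
\]
This contradicts \eqref{691}.

For the last assertion, the inclusion $\Diff(M)\to\Diff^1(M)$ is a weak equivalence. So a lift of $\pi$ to $\Diff^1(M)$ would give a coherent realization.
\end{proof}

\subsection{Realizing automorphisms of the intersection form}
If we prescribe only the action on homology, Lemma \ref{lift} is not needed, and we can include dimension $4$.

\begin{corollary}\label{highly}
Let $n\geq2$, and let $M$ be a closed oriented $(n-1)$-connected smooth $2n$-manifold. Assume that $b_n(M)\geq24$ if $n$ is odd, and that $\min(b_n^+,b_n^-)\geq24$ if $n$ is even. Let $\pi$ be a finite-index subgroup of the automorphism group of the intersection form. Then there is no smooth $M$-bundle over $B\pi$ whose monodromy on $H_n(M;\Z)$ is the given action. In particular, no action of $\pi$ on $M$ by $C^1$ diffeomorphisms induces the given action.
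\end{corollary}

\begin{proof}
If $n$ is odd, then $H_n(M;\Q)$ contains $V$ as a symplectic summand.

If $n$ is even, the form is unimodular and indefinite. Over $\Q$ it is therefore diagonal with entries $\pm1$, so it contains the hyperbolic space $V\oplus V^\vee$ as an orthogonal summand.

In both cases we get a $\Q$-homomorphism from $\Sp_{24}$ to the isometry group of $H_n(M;\Q)$. It maps some finite-index subgroup $\Gamma\leq\Sp_{24}(\Z)$ into $\pi$. A bundle over $B\pi$ would pull back to a bundle $E\to B\Gamma$ with $\chi_E=-V+b$ or $\chi_E=2V+b$. Both contradict \eqref{691}.
\end{proof}

\end{document}
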